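\documentclass{article}

\usepackage{amsmath}
\usepackage{amsfonts}

\newcommand{\ms}{\medskip}
\newcommand{\noi}{\noindent}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{{\cal F}}
\newcommand{\A}{{\cal A}}
\newcommand{\LL}{{\cal L}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fk}{{\mathfrak k}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}

\def\endproof{\hfill\vrule height4pt width6pt depth2pt}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}

\title{A Stone--Weierstrass Theorem for Flows on Compact Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

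\begin{document}

\maketitle

\begin{abstract}
We show that Cartan's list of infinite primitive Lie algebras also
describes the Lie algebras of closed groups of diffeomorphisms of a
compact manifold, without assuming that the group is defined by
differential equations. It follows that Hamiltonian flows generate a
dense subgroup of the Hamiltonian group exactly when they act
transitively on pairs of points, and that the flows of an open and dense
set of pairs of vector fields generate a dense subgroup of the identity
component of the diffeomorphism group.
\end{abstract}


\section{Introduction}

\addtocounter{thm}{-1}

Let $M$ be a compact connected manifold without boundary, of dimension
$d\geq 2$. Give the Lie algebra $\Vect(M)$ and the group $\Diff(M)$ their
$C^\infty$ topologies. Which diffeomorphisms can be approximated by
composing the flows of a given family $\F$ of vector fields? At the level
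of Taylor series there is a classical answer, due to Cartan \cite{Ca,Gu}
and, over the reals, to Morimoto--Tanaka \cite{MT} and Shnider \cite{Sh}:

\begin{thm}
\label{thm:cartan}
Let $\fl$ be a closed, infinite-dimensional Lie algebra of formal vector
fields on $\R^d$. Suppose that its values at the origin span $\R^d$, and
that its elements vanishing there form a maximal subalgebra. Then, in
suitable formal coordinates, either the elements of $\fl$ are holomorphic
for a complex structure on $\R^d$, or $\fl$ is one of the following
``real'' algebras: all fields; all contact fields; all fields preserving
the standard symplectic or volume form, either exactly or up to a
constant factor.
\end{thm}

\noi This governs groups which are defined by differential equations. But
the closure of the group $G_\F$ generated by the flows of $\F$ comes with
no such equations. It is not even evident that it contains a nontrivial
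diffeomorphism with small support.

The global problem has been approached from two sides. Ghys asked for the
closed transitive groups of homeomorphisms of the circle \cite{Gh}, and
those containing a nonconstant path were found by Giblin and Markovic
\cite{GM}. On the $2$-sphere, Kwakkel and Tal began the classification of
closed groups containing the rotations \cite{KT}, and Lakatos and Tal
proved that a group of diffeomorphisms properly extending the M\"obius
group is $4$-transitive \cite{LT}. In control theory, Agrachev and
Caponigro obtained the whole identity component $\Diff_0(M)$ from a
bracket generating family, provided its fields may be multiplied by
arbitrary functions \cite{AC}. Without this freedom, Agrachev and Sarychev
showed that a generic pair of fields can steer any finite set of points
\cite{AS1}. To approximate diffeomorphisms they had to assume an
approximation property of the Lie algebra generated \cite{AS1,AS2}.
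Properties of this kind have been verified by computing brackets for
particular families on Euclidean spaces, tori and spheres
\cite{CLT,AS2,BT,AK}. On $\R^d$, steering finite sets does not in general
imply approximating maps \cite{CLLS}. As far as we know, neither a
classification nor a finite criterion for density was available on a
general compact manifold.

Call a closed subspace of $\Vect(M)$ {\sl saturated\/} if it is invariant
under the flows of its own elements. Examples are the Lie algebra of any
closed subgroup of $\Diff(M)$, and the smallest saturated algebra $L(\F)$
containing $\F$. (The remaining terms are defined in \S2.) We prove:

\begin{thm}
\label{thm:main}
Let $L\subset\Vect(M)$ be saturated, primitive and infinite-dimensional.
Then there is a finite covering $M\to\bar M$ such that $L$ is the lift of
an algebra $\bar L\subset\Vect(\bar M)$ of one of the following types.
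\begin{enumerate}
\item[\rm (W)] $\bar L=\Vect(\bar M)$.
\item[\rm (K)] $\bar L$ consists of all fields preserving a contact
structure.
\item[\rm (H)] $\bar L$ preserves a symplectic form up to scale, and
contains all Hamiltonian fields.
\item[\rm (S)] $d\geq3$, and $\bar L$ preserves a volume form up to scale
and contains all exact fields.
\end{enumerate}
The covering is trivial if $L$ separates points.
\end{thm}

\noi In types (H) and (S), $\bar L$ has finite codimension among all
fields preserving the structure. A group is {\sl $N$-transitive\/} if it
acts transitively on ordered $N$-tuples of distinct points.

\begin{cor}
\label{cor:two}
If $G_\F$ is $2$-transitive, then $L(\F)$ is finite-dimensional or is
itself of one of these four types. If $G_\F$ is $N$-transitive for all
$N$, and preserves neither a contact structure nor a volume form up to
scale, then it is dense in $\Diff_0(M)$.
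\end{cor}

For Hamiltonian flows there are no exceptions at all:

\begin{thm}
\label{thm:ham}
Let $\F$ be a family of Hamiltonian vector fields on a compact connected
symplectic manifold $(M,\omega)$. Then $G_\F$ is dense in $\Ham(M)$ if and
only if it is $2$-transitive.
\end{thm}

We also obtain a rank condition for $\Diff_0(M)$, in the manner of the
Chow--Rashevskii theorem. Write $\mathrm{Lie}(\F)$ for the span of $\F$
and its iterated brackets.

\begin{thm}
\label{thm:rank}
Fix $x_0\in M$, and suppose that
\begin{enumerate}
\item[\rm (R1)] $\mathrm{Lie}(\F)$ realizes every $2$-jet of a vector
field at $x_0$, and
\item[\rm (R2)] $\mathrm{Lie}(\F)\to T_{x_0}M\oplus T_yM$ is onto for
every $y\neq x_0$.
\end{enumerate}
Then $G_\F$ is dense in $\Diff_0(M)$. These conditions hold for an open
and dense set of pairs $\F=\{X,Y\}$. If $M$ and $\F$ are real analytic,
they are equivalent to the density of $\mathrm{Lie}(\F)$ in $\Vect(M)$.
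\end{thm}

In passing from a Lie algebra to an associative one we follow
Gotay, Grabowski and Grundling \cite{GGG}, who
ruled out finite-dimensional quantizations of compact symplectic
manifolds. They attach to a Lie ideal $L$ of a Poisson algebra $P$ the set
$\{f \mid \{f,P\}\subset L\}$. By the Leibniz rule this is an
\emph{associative} algebra. It leads them to a maximal ideal, that is, to
a point at which all brackets vanish, and transitivity excludes such a
point. Their construction needs $L$ to have finite codimension, which for
us is part of the conclusion. We attach to $L$ the associative
algebra of pseudodifferential operators preserving it. Its scalar symbols
turn out to be dense in the continuous functions on the cosphere bundle.
Infinite-dimensionality, in place of finite codimension, then supplies a
point of that bundle at which the bracket can be examined, and
transitivity again finishes the argument.

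The two analytic tools are not new. Pseudodifferential operators built
from flows are used by Androulidakis and Skandalis \cite{AnS}, and defect
measures are due to G\'erard \cite{Ge} and Tartar \cite{Ta}. That brackets
of rapidly oscillating fields produce slowly varying ones is a familiar
principle of control theory.


\section{On Saturated Algebras and Their Jets}

\begin{defn}
{\rm A subspace $L\subset\Vect(M)$ is {\sl transitive\/} if it spans $TM$.
It is {\sl primitive\/} if it is transitive and preserves no foliation of
a nonempty open set with leaves of dimension strictly between $0$ and $d$.
It {\sl separates points\/} if $L\to T_xM\oplus T_yM$ is onto whenever
$x\neq y$.}
\end{defn}

Separation implies primitivity. Indeed, a field which preserves a
foliation and is tangent to a plaque at one point is tangent to it at
every point.

Differentiating $\exp(tX)^*Y$ shows that a saturated subspace is a Lie
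algebra. Trotter's product formula holds in $\Diff(M)$, so the fields whose
flows lie in a given closed subgroup form a saturated algebra.

The algebra $L(\F)$ is the closed span of the $G_\F$-translates of $\F$.
For the flows of this span lie in the closure of $G_\F$, which leaves the
span invariant. By Sussmann's orbit theorem \cite{Su}, the values of
$L(\F)$ are the tangent spaces to the orbits of $G_\F$ in $M^N$. Since the
space of pairs of distinct points is connected, $G_\F$ is $2$-transitive if
and only if $L(\F)$ separates points. Moreover, the flow of a
time-dependent field is a limit of products of flows of its values. Hence
$G_\F$ is dense in $\Diff_0(M)$ when $L(\F)=\Vect(M)$, and similarly in the
Hamiltonian case.

If $X$ and $Y$ are real analytic, then $\exp(tX)^*Y$ is analytic in $t$,
with Taylor coefficients $\ad_X^kY/k!$. So for analytic $\F$, the algebra
$L(\F)$ is simply the closure of $\mathrm{Lie}(\F)$.

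\begin{defn}
{\rm A {\sl symplectic\/} (resp.\ {\sl volume\/}) {\sl form up to scale\/}
is an atlas of local symplectic (resp.\ volume) forms $\Omega$ which differ
on overlaps by locally constant factors. We regard it as a closed form
with values in a flat real line bundle $\Lambda$. A field $X$ {\sl
preserves\/} it if the Lie derivative of $\Omega$ along $X$ is
$c(X)\Omega$ for a constant $c(X)$. The field is {\sl Hamiltonian\/}
(resp.\ {\sl exact\/}) if $i_X\Omega$ is the differential of a
$\Lambda$-valued form.}
\end{defn}

\noi The cohomology of $\Lambda$ is finite-dimensional, so the Hamiltonian
or exact fields have finite codimension among those preserving the
structure. When $d=2$ we count a volume form as symplectic.

\ms

Let $L$ be saturated and transitive, so that $G_L$ is transitive. If
$X_1,\dots,X_d\in L$ give a basis of $T_xM$ and
$\sigma_t=\exp(\sum t_jX_j)$, then $t\mapsto\sigma_t(x)$ is a chart at $x$.
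Consequently $G_L$-invariant fields of geometric objects are smooth, and
the $k$-jets of elements of $L$ form a vector bundle $J^kL$.

Let $\fl_x$ be the closure of the algebra of Taylor series of $L$ at $x$.
Let $L_x\subset L$ and $\fl_x^0\subset\fl_x$ be the subalgebras vanishing
at $x$, and let $\fg_x=\{dX_x\mid X\in L_x\}$ be the linear isotropy
algebra. If $\fl_x$ is finite-dimensional, then $J^{k+1}L\to J^kL$ is
bijective for large $k$. The $k$-jet of $X\in L$ then satisfies a linear
ordinary differential equation along every curve, so $L\to\fl_x$ is
injective. Thus $\fl_x$ is infinite-dimensional whenever $L$ is.

\begin{prop}
\label{prop:jets}
Let $L$ be saturated, primitive and infinite-dimensional. Then $\fl_x$ is
one of the real algebras of Theorem~\ref{thm:cartan}. Unless it consists
of all formal fields, $L$ preserves, accordingly, a contact structure, a
symplectic form up to scale, or a volume form up to scale.
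\end{prop}

\noi\emph{Proof.} Suppose that $\fl_x^0$ is not maximal. An intermediate
subalgebra gives a nonzero proper subspace $W\subset T_xM$ such that
\begin{equation}
\label{eq:W}
X,Y\in L,\quad X(x),Y(x)\in W\quad\Longrightarrow\quad [X,Y](x)\in W.
\end{equation}
In particular $\fg_xW\subset W$. Define a distribution near $x$ by
$W_{\sigma_t(x)}=d\sigma_t(W)$. Given $X\in L$, write
$\exp(sX)\sigma_t(x)=\sigma_{t(s)}(x)$. The isotopy
$\sigma_{t(s)}^{-1}\exp(sX)\,\sigma_t$ starts at the identity and fixes
$x$. By saturation its generator lies in $L_x$, so its derivative at $x$
preserves $W$. Thus the distribution is $L$-invariant.

Let $X,Y$ be as in (\ref{eq:W}), and let $w,w'$ be sections of the
distribution with the same values at $x$. Expanding $[X-w,Y-w'](x)=0$
gives
\[
[w,w'](x)\equiv-[X,Y](x)\equiv0\pmod W.
\]
So the distribution is involutive at $x$, and by invariance near $x$. This
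contradicts primitivity, and Theorem~\ref{thm:cartan} applies.

In the holomorphic case $\fg_x$ contains no element of real rank one. The
operator $X\mapsto j^1X \bmod J^1L$ then has injective symbol
$v\mapsto\xi\otimes v \bmod \fg_x$. As $M$ is compact, its kernel is
finite-dimensional. But the kernel contains $L$, so this case does not
occur.

In the contact case $\fg_x$ preserves a unique hyperplane. In the
symplectic case with $d\geq4$ it preserves a unique line in
$\bigwedge^2T_x^*M$. In the volume case, including $d=2$, $L_x$ fixes a
unique connection on the density bundle at $x$. Being canonical, these
objects form a $G_L$-invariant field. Its Taylor series at $x$ is
$\fl_x$-invariant and has the standard value at $x$, so by transitivity it
is the standard one.

Hence the hyperplane field is a contact structure, and the connection is
flat. A local generator $\omega$ of the line field satisfies
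$d\omega=\theta\wedge\omega$ with $d\theta=0$, so it may be chosen closed,
and it is then unique up to a constant. The parallel densities and the
closed generators give the required forms up to scale.
\endproof

\begin{prop}
\label{prop:cover}
Under the same hypotheses, $L$ is the lift, by a finite covering
$M\to\bar M$, of a saturated algebra which separates points. The fibre
through $x$ consists of the points $y$ with $L_y=L_x$.
\end{prop}

\noi\emph{Proof.} We first show that $L_x=L_y$ if
$L\to T_xM\oplus T_yM$ is not onto. Let $\hat L$ be the closure of the
image of $L$ in $\fl_x\oplus\fl_y$. These spaces are linearly compact, so
$\hat L$ projects onto both summands, and $I=\hat L\cap\fl_x$ is an ideal
of $\fl_x$. By transitivity $\fl_x^0$ contains no nonzero ideal. If
$I\neq0$, maximality therefore gives $I+\fl_x^0=\fl_x$, and evaluation at
$x,y$ is onto. So $I=0$, likewise $\hat L\cap\fl_y=0$, and $\hat L$ is the
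graph of a topological isomorphism.

Let $\fk\subset\fl_x$ correspond to $\fl_y^0$. It is open, has codimension
$d$, and contains no nonzero ideal. Suppose that some $X\in\fk$ has
$X(x)\neq0$. Each real algebra has a nonzero ideal consisting of the
fields which come from potentials: the fields themselves, contact
Hamiltonians, Hamiltonians, or $(d-2)$-forms. On potentials $\ad_X$ acts
as $X$ plus a term of order zero. By solving the formal Cauchy problem $m$
times, we can write any potential as $\ad_X^m$ of one which vanishes to
order $m$. Since $\fk$ is open, it contains this whole ideal, a
contradiction. Thus $\fk=\fl_x^0$ and $L_x=L_y$.

The relation $L_x=L_y$ is therefore closed, and it is $G_L$-invariant. Its
classes are discrete. For if a class accumulated at its point $x$, a
limiting direction would be annihilated by $\fg_x$, which none of the real
algebras allows. So the classes are finite, and of equal size by
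transitivity.

When $L_x=L_y$, the map $\sigma_t(x)\mapsto\sigma_t(y)$ is a local
diffeomorphism which takes each point to an equivalent one. By counting,
these maps give all the equivalences near $x$. The quotient map is thus a
covering of manifolds. The group $G_L$ descends to the quotient, and so
does $L$, which there separates points.
\endproof


\section{Proofs}

We start with two results on invariant spaces of sections. Until the end
of the proof of Theorem~\ref{thm:main}, $L$ is saturated and separates
points.

Let $E\to M$ be a real vector bundle on which $L$ acts by first order
operators $\LL_X$. We assume that they depend linearly on $X$ and have the
local form
\[
\LL_X=\partial_X+\rho_X,
\]
with $\rho_X$ a matrix function. At a zero $x$ of $X$, the value
$\rho_X(x)$ is a well-defined endomorphism of $E_x$. The operator
$e^{\LL_X}$ is defined by solving the transport equation.

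Let $N\subset\Gamma(E)$ be a closed subspace invariant under all
$e^{\LL_X}$. We write $N^\circ$ for the space of \emph{smooth}
$E^*$-valued densities which annihilate $N$. We write $\A$ for the algebra
of classical pseudodifferential operators of order zero which map
$N_\C=N\otimes\C$ into itself. Principal symbols $\sigma(A)$ are functions
on the bundle $S^*M$ of cotangent rays. Finally, $Y\in L$ {\sl fixes\/} a
nonzero covector $\xi\in T_x^*M$ if $Y(x)=0$ and $\xi\circ dY_x=0$.

\begin{prop}
\label{prop:alg}
\begin{enumerate}
\item[\rm (a)] A smooth section annihilated by $N^\circ$ lies in $N$.
\item[\rm (b)] The scalar symbols of elements of $\A$ are dense in
$C(S^*M)$. Also, $N_\C$ is preserved by an operator of order $-1$ with
positive scalar symbol.
\item[\rm (c)] Assume $\fg_x\supset\mathfrak{sl}(T_xM)$, and let $Y$ fix
$\xi\in T_x^*M$. Then there is an $A\in\A$ whose symbol at every
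$(x',\xi')$ has the form $\rho_{Y'}(x')$ with $Y'$ fixing $\xi'$, and
equals $\rho_Y(x)$ at $(x,\xi)$.
\end{enumerate}
\end{prop}

\noi\emph{Proof.} Let $V\subset L$ be a finite-dimensional subspace which
spans $TM$. Choose a neighbourhood of $0$ in $V$ on which every map
$t\mapsto\exp(t)(x)$ is a submersion. For a distribution $k$ with compact
support in this neighbourhood, put
\[
A_ks=\int_V k(t)\,e^{\LL_t}s\;dt .
\]
Since $N$ is closed and invariant, $A_k$ preserves $N_\C$.

(a) If $k$ is smooth, then $A_k$ has a smooth kernel. Its transpose
therefore takes any distribution $\lambda$ annihilating $N$ into
$N^\circ$. If $N^\circ$ annihilates $s$, then
$\langle\lambda,A_ks\rangle=0$. Letting $k$ tend to the delta function
gives $\langle\lambda,s\rangle=0$, and $s\in N$ by the Hahn--Banach
theorem.

(b) Let $F$ be a smooth function on $V^*$, homogeneous of degree $m$
outside a ball. Let $\chi$ be a cutoff on $V$ with small support, equal to
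$1$ near $0$. Define an operator of the above kind by
\[
(A_Fs)(x)=F(-i\partial_t)\bigl(\chi(t)\,(e^{\LL_t}s)(x)\bigr)\Big|_{t=0}.
\]
In local coordinates
\[
(e^{\LL_t}s)(x)=R(t,x)\,s\bigl(\exp(t)(x)\bigr),\qquad
R(t,x)=1+\rho_t(x)+O(|t|^2).
\]
Complete $z=\exp(t)(x)-x$ to coordinates $(z,w)$ on $V$ near $0$, depending
smoothly on $x$. The distribution defining $A_F$ is conormal at $t=0$, with
a classical symbol of order $m$. This property is invariant under changes
of coordinates \cite[\S18.2]{Ho}, and integration over $w$ merely restricts
the symbol. Hence $A_F$ is a classical pseudodifferential operator of
order $m$.

Define $\mu:T^*M\to V^*$ by $\mu(x,\xi)(X)=\xi(X(x))$, and write
\[
\xi\bigl(\exp(t)(x)-x\bigr)=\mu(x,\xi)(t)+r(t,x,\xi).
\]
Then $r$ is linear in $\xi$ and vanishes to second order at $t=0$. By the
formula for a pseudodifferential operator applied to an oscillating
function \cite[Ch.~VIII]{Tay}, the full symbol of $A_F$ is asymptotic to
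\[
\sum_\beta\frac1{\beta!}\,(\partial^\beta F)(\mu)\,
(-i\partial_t)^\beta\bigl(R\,e^{ir}\bigr)\Big|_{t=0}.
\]
The term with index $\beta$ has order at most $m-\lceil|\beta|/2\rceil$.
When $|\beta|=2$, its part of order $m-1$ comes from differentiating $r$,
and so is scalar. Regarding $dF(\mu)$ as an element of $V$, we conclude
that the symbol is
\begin{equation}
\label{eq:symbol}
F(\mu)-i\rho_{dF(\mu)}(x)+(\mbox{scalar of order }m-1)
+(\mbox{order }m-2).
\end{equation}

Taking $F(\tau)=|\tau|^{-1}$ at infinity gives the operator of order $-1$.
Taking $F(\tau)=\tau(X)/|\tau|$ shows that $\xi(X)/|\mu|$ is the symbol of
an element of $\A$. Now $L$ separates points. So for any two distinct rays
$[\xi],[\eta]$ there is an $X\in L$ with
\begin{equation}
\label{eq:sep}
\xi(X)>0>\eta(X).
\end{equation}
As $V$ varies, these real symbols therefore separate the points of $S^*M$,
and the Stone--Weierstrass theorem applies.

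(c) The hypothesis says that the cotangent lifts of elements of $L$ span
the tangent space of $T^*M$ at $(x,\xi)$. So we can choose $V\ni Y$ such
that $\mu$ is an immersion there. By (\ref{eq:sep}) and compactness, we
can enlarge $V$ so that no other ray has the same image as $[\xi]$. Near
the ray of $\mu(x,\xi)$ the cone $\Sigma=\mu(T^*M\setminus0)$ is then a
submanifold, and $\mu$ is a diffeomorphism onto it.

An element $Y'\in V$ annihilates the image of $d\mu$ at $(x',\xi')$
exactly when it fixes $\xi'$. Hence there is an $F$ of degree $1$,
supported in a narrow cone about this ray, which vanishes on $\Sigma$ and
has differential $Y$ along the ray. By (\ref{eq:symbol}), $iA_F$ has order
zero and symbol $\rho_{Y'}(x')+f$. Here $Y'=dF(\mu(x',\xi'))$ fixes $\xi'$,
and $f$ is a scalar function supported where $\mu$ is an embedding. We can
write $f=F'\circ\mu$ with $F'$ of degree zero. Then $A=iA_F-A_{F'}$ is as
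required.
\endproof

\ms

Fix a metric on $E$ and a positive density on $M$. We use the following
theorem of \cite{Ge,Ta}. Let $u_k$ tend weakly to zero in $L^2(E_\C)$.
After passing to a subsequence, there are a finite positive measure $\nu$
on $S^*M$ and a measurable field $m$ of nonnegative Hermitian endomorphisms
of trace one such that
\begin{equation}
\label{eq:defect}
\langle Cu_k,u_k\rangle\longrightarrow\int_{S^*M}\tr(\sigma(C)\,m)\,d\nu
\end{equation}
for every classical operator $C$ of order zero. We call $(m,\nu)$ the {\sl
defect measure\/}. The mass of $\nu$ is $\lim\|u_k\|^2$. If $N$ is
infinite-dimensional, an orthonormal sequence in $N$ provides a defect
measure with $\nu\neq0$.

\begin{prop}
\label{prop:point}
Let $(m,\nu)$ be the defect measure of a sequence in $N_\C$. Then
$\nu$-almost every point of $S^*M$ has the following property. If $B$ is a
classical operator of order zero with $\langle Bu,v\rangle=0$ for all
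$u,v\in N_\C$, then at that point
\begin{equation}
\label{eq:point}
\tr\bigl(\sigma(A')^*\sigma(B)\sigma(A)\,m\bigr)=0
\qquad\mbox{for all }A,A'\in\A .
\end{equation}
\end{prop}

\noi\emph{Proof.} Let $S\in\A$ have scalar symbol $f$. Then
$\langle BSAu_k,A'u_k\rangle=0$. By (\ref{eq:defect}), the left side of
(\ref{eq:point}) has zero integral against $f\,d\nu$. By
Proposition~\ref{prop:alg}(b) it vanishes almost everywhere. The products
$\sigma(A')^*\sigma(B)\sigma(A)$ lie in a separable space of continuous
sections, so one null set serves for them all.
\endproof

\ms

\emph{Proof of Theorem \ref{thm:main}.} By Proposition~\ref{prop:cover} we
may assume that $L$ separates points. Proposition~\ref{prop:jets} leaves
four cases. In each we choose an infinite-dimensional invariant space $N$
which is closed under a bracket. For $\alpha\in N^\circ$ the form
\[
B_\alpha(u,v)=\langle\alpha,[u,v]\rangle
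\]
then vanishes on $N\times N$. We extend it bilinearly and identify it with
an operator by $\langle B_\alpha u,v\rangle=B_\alpha(u,\bar v)$.

Proposition~\ref{prop:point} will give one linear equation, at one point,
which is satisfied by all $\alpha\in N^\circ$. To propagate it, note that
$N^\circ$ is invariant under the transposed action of $L$ and of its
flows. This has the following consequence.
\begin{enumerate}
\item[$(*)$] Let $\Phi(\alpha)$ be a tensor field, possibly twisted by a
line bundle, which depends linearly and equivariantly on $\alpha$. Then
the values $\Phi(\alpha)(x)$, $\alpha\in N^\circ$, form a $\fg_x$-invariant
subspace, and $G_L$ carries these subspaces to one another.
\end{enumerate}

\ms

\noi{\bf The symplectic case.} Let $d=2n$, and let $\omega$ denote the
local forms. Take $E=\Lambda$ and $\LL_Xf=Xf-c(X)f$. With
$i_{X_f}\omega=df$, let $N=\{f\mid X_f\in L\}$. Since
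$X_{\LL_Xf}=[X,X_f]$, this space is invariant, and it is closed under
$[f,g]=X_fg$. It is infinite-dimensional because the Hamiltonian fields in
$L$ have finite codimension.

Locally $\alpha=h\,|\omega^n|$. Integration by parts gives
\[
B_\alpha(f,g)=\int_M h\,(X_fg)\,|\omega^n|=\int_M g\,(X_hf)\,|\omega^n| .
\]
So $B_\alpha$ has order one, with symbol proportional to $\xi(X_h)$.
Compose it with the operator of order $-1$ from
Proposition~\ref{prop:alg}(b), and apply Proposition~\ref{prop:point}. We
obtain one nonzero covector $\xi\in T_x^*M$ with $\xi(X_h(x))=0$ for all
$\alpha\in N^\circ$. As $\fg_x$ is irreducible, $(*)$ shows that $X_h=0$
everywhere. Thus every $h$ is locally constant.

Suppose that $\alpha\neq0$. Then we can rescale each local form so that
$h=1$. The transition constants now satisfy $c\,|c|^n=1$, so they equal
$1$. Hence $\omega$ is a global form and $\alpha=|\omega^n|$. But then
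$1\in N$ and $\langle\alpha,1\rangle\neq0$, which is absurd. So
$N^\circ=0$, and $N=\Gamma(\Lambda)$ by Proposition~\ref{prop:alg}(a).

\ms

\noi{\bf The contact case.} Let $d=2n+1$, let $\cal D$ be the contact
distribution, and take $E=TM/{\cal D}$. Contact fields correspond
bijectively to sections of $E$, and we let $N$ correspond to $L$.

Choose a local contact form $\vartheta$ with Reeb field $Z$, and put
$\Omega=\vartheta\wedge(d\vartheta)^n$. The field with $\vartheta(X_f)=f$ is
$X_f=fZ+Y_f$, where $Y_f\in{\cal D}$ depends linearly on $df|_{\cal D}$.
One has $[f,g]=X_fg-(Zf)g$ and $\dv X_f=(n+1)Zf$. So for
$\alpha=h\,|\Omega|$,
\[
B_\alpha(f,g)=-\int_M g\,\bigl(X_fh+(n+2)\,h\,Zf\bigr)\,|\Omega| .
\]
This again has order one. Its symbol is proportional to $\xi(Z_\alpha)$,
where $Z_\alpha$ is the vector field defined by
$Z_\alpha f=Y_fh+(n+2)h\,Zf$. Note that $\vartheta(Z_\alpha)=(n+2)h$.

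As before, at some point $x$ the vectors $Z_\alpha(x)$ form a proper
subspace. Being the symbol of $B_\alpha$, the field $Z_\alpha$ depends
equivariantly on $\alpha$ up to a line bundle, so $(*)$ applies. Every
proper $\fg_x$-invariant subspace lies in ${\cal D}_x$. Hence $h(x)=0$ for
all $\alpha$, and by $(*)$ the same holds at every point. Thus $N^\circ=0$
and $N=\Gamma(E)$.

\ms

The remaining cases use $E=TM$ and $\LL_X=\ad_X$, so that $\rho_X=-dX$.
Given a local volume form $\Omega$, write $\alpha=a\otimes|\Omega|$ with
$a$ a $1$-form. Since $a([X,Y])=X\,a(Y)-Y\,a(X)-da(X,Y)$,
\begin{equation}
\label{eq:B}
B_\alpha(X,Y)=\int_M\bigl(-da(X,Y)-a(Y)\dv X+a(X)\dv Y\bigr)\,|\Omega| .
\end{equation}
We write $\xi^\perp\subset T_xM\otimes\C$ for the kernel of $\xi$.

\ms

\noi{\bf The volume case, $d\geq3$.} Let $N=\{X\in L\mid c(X)=0\}$, and use
the invariant local forms $\Omega$ in (\ref{eq:B}). On $N\times N$ the form
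$B_\alpha$ agrees with an operator of order zero with symbol $-da$.

Let $(m,\nu)$ come from an orthonormal sequence in $N$. Its terms are
divergence-free, so by (\ref{eq:defect}) the range of $m$ lies in
$\xi^\perp$ almost everywhere. Choose a point $(x,\xi)$ where this holds
together with (\ref{eq:point}). The elements of $L$ which fix $\xi$ induce
all real traceless endomorphisms of $\xi^\perp$. These generate the full
matrix algebra, since $d-1\geq2$. By Proposition~\ref{prop:alg}(c), every
endomorphism of $\xi^\perp$ is therefore the restriction of some
$\sigma(A)(x,\xi)$.

Take an eigenvector of $m$ with positive eigenvalue. Choose $\sigma(A)$ and
$\sigma(A')$ to send it to arbitrary vectors of $\xi^\perp$, and to vanish
on its orthogonal complement in $\xi^\perp$. Then (\ref{eq:point}) says
that $da_x$ vanishes on $\xi^\perp$. So the forms $da_x$ make up a proper
subspace of $\bigwedge^2T_x^*M$, which is an irreducible
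$\mathfrak{sl}(T_xM)$-module. By $(*)$, $da=0$ everywhere.

Stokes' Theorem now shows that $N^\circ$ annihilates every exact field. By
Proposition~\ref{prop:alg}(a), the exact fields lie in $L$.

\ms

\noi{\bf The case of all formal fields.} Let $N=L$, and let $|\Omega|$ be
any positive density. We first find a sequence in $L_\C$ whose divergences
are bounded.

Let $u_k\in L$ be orthonormal, with defect measure $(m,\nu)$. Consider the
operators $A\in\A$ with $\xi\circ\sigma(A)=0$ at every point. By
Proposition~\ref{prop:alg}(c), their symbols at a given $(x,\xi)$ include
all real endomorphisms with range in $\xi^\perp$. These have no common
kernel, because $d\geq2$. By separability, one such $A$ has
$\sigma(A)m\neq0$ on a set of positive measure. Then $w_k=Au_k$ lies in
$L_\C$ and tends weakly to zero, while $\lim\|w_k\|>0$ by
(\ref{eq:defect}). The operator $\dv\circ A$ has order zero, so $\dv w_k$
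also tends weakly to zero in $L^2$.

Now let $L$ act on $E'=TM\oplus\R$ by
\[
\LL_Y(X,h)=\bigl([Y,X],\;Yh-X(\dv Y)\bigr).
\]
Because $\dv[Y,X]=Y\dv X-X\dv Y$, the graph
$N'=\{(X,\dv X)\mid X\in L\}$ is a closed invariant subspace. By
(\ref{eq:B}), for $\alpha\in N^\circ$ the form of order zero with symbol
\[
b\bigl((v,h),(v',h')\bigr)=-da(v,v')-a(v')\,h+a(v)\,h'
\]
vanishes on $N'\times N'$.

Let $(m',\nu')$ be a defect measure of $(w_k,\dv w_k)$. Since
$\lim\|w_k\|>0$, the $TM$-block of $m'$ is nonzero on a set of positive
measure. Choose a point $(x,\xi)$ of this set at which (\ref{eq:point})
holds for $N'$. There $m'=\sum_jz_jz_j^*$, with $z_j=(v_j,h_j)$ and some
$v_j\neq0$.

Given $\alpha\in N^\circ$, choose $Y\in L$ with zero $1$-jet at $x$ and
$d(\dv Y)_x=a_x$. This is possible because $L$ realizes all $2$-jets. Then
$Y$ fixes $\xi$, and $\rho_Y(x)(v,h)=(0,-a(v))$. Apply (\ref{eq:point}) with
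$A'=1$ and with $A$ given by Proposition~\ref{prop:alg}(c) for $N'$:
\[
0=\sum_j b\bigl(\rho_Y(x)z_j,\bar z_j\bigr)=\sum_j|a(v_j)|^2 .
\]
The vectors $v_j$ do not depend on $\alpha$, so the covectors $a_x$ form a
proper subspace of $T_x^*M$. By $(*)$, $N^\circ=0$. Hence $L=\Vect(M)$.
\endproof

\ms

Corollary~\ref{cor:two} follows by taking $L=L(\F)$. Indeed,
$N$-transitivity gives $\dim L\geq Nd$, and a symplectic form up to scale
determines a volume form up to scale.

\ms

\emph{Proof of Theorem \ref{thm:ham}.} Suppose that $G_\F$ is
$2$-transitive. As in \cite{GGG}, we use the invariance of the inner
product $\int_Mfg\,\omega^n$. If $L(\F)$ were finite-dimensional, let $f_j$
be an orthonormal basis of its zero-mean Hamiltonians. The function
$\sum_j(f_j(x)-f_j(y))^2$ on $M\times M$ would be $G_\F$-invariant. It would
then be constant off the diagonal, and hence zero, which forces $L(\F)=0$.

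So $L(\F)$ is infinite-dimensional, and Corollary~\ref{cor:two} applies.
Since $\fg_x$ preserves $\omega_x$, the type is (H). The invariant
structure is that of $\omega$, by the uniqueness noted in the proof of
Proposition~\ref{prop:jets}. Thus $L(\F)$ contains all Hamiltonian fields.

Conversely, if $G_\F$ is dense, then $L(\F)$ is nonzero and
$\Ham(M)$-invariant. It is therefore transitive. For $x\neq y$, its image
in $T_xM\oplus T_yM$ projects onto both summands and is invariant under
$\mathfrak{sp}(T_xM)\oplus\mathfrak{sp}(T_yM)$. So $L(\F)$ separates points.
\endproof

\ms

\emph{Proof of Theorem \ref{thm:rank}.} By (R2), $L=L(\F)$ is transitive.
By (R1), $\fg_x=\mathfrak{gl}(T_xM)$ at $x_0$, and hence everywhere, so $L$
is primitive. The graded algebra associated with $\fl_{x_0}$ contains all
quadratic fields. It is infinite-dimensional, because
\[
[x_1^2\partial_1,\;x_1^k\partial_2]=k\,x_1^{k+1}\partial_2 .
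\]
Only type (W) is compatible with (R1), and the covering is trivial by
(R2). Thus $L=\Vect(M)$. In the analytic case $L$ is the closure of
$\mathrm{Lie}(\F)$, which gives the last assertion, the converse being
clear.

We show next that the two conditions together are open. Finitely many
brackets suffice for (R1), so (R1) is open. In a chart at $x_0$, the map
\[
Z\mapsto\Bigl(Z(x_0),\;\frac{Z(y)-Z(x_0)}{|y-x_0|}\Bigr)
\]
is close to $Z\mapsto(Z(x_0),dZ_{x_0}(e))$ for a unit vector $e$ when $y$ is
close to $x_0$. Hence these same brackets give (R2) on a punctured
neighbourhood of $x_0$, which can be kept fixed under small perturbations.
The complement of this neighbourhood is compact, and is handled by finitely
many more brackets.

For the density of (R1), let $x'=(x_2,\dots,x_d)$ and consider the germs
\[
X=\partial_1,\qquad
Y=\sum_{|\beta|\leq2}\;\sum_{l=1}^d x_1^{n(\beta,l)}x'^{\,\beta}\partial_l ,
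\]
where the $n(\beta,l)$ are distinct positive multiples of $3$. If
$j+|\beta|\leq2$, the $2$-jet of $\ad_X^{\,n(\beta,l)-j}Y$ at the origin is a
nonzero multiple of $x_1^jx'^{\,\beta}\partial_l$. So this pair satisfies
(R1). A certain determinant, which is a polynomial in a finite jet of the
pair at $x_0$, is therefore not identically zero. It follows that (R1)
holds on an open dense set.

For (R2) we use the transversality argument of \cite{Lo,AS1}. We may assume
that $X(x_0)$ and $Y(x_0)$ are nonzero. Let $y\neq x_0$. The condition
$X(y)=Y(y)=0$ has codimension $2d$. If $X(y)\neq0$, rectify $X$ near $x_0$
and near $y$. This shows that the vectors
\[
\bigl(\ad_X^jY(x_0),\;\ad_X^jY(y)\bigr),\qquad 0\leq j\leq3d,
\]
depend submersively on the jets of $Y$ at the two points. Their failure to
span is thus a condition of codimension at least $d+2$. The same holds with
$X$ and $Y$ interchanged. All these codimensions exceed $d$. By Thom's
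transversality theorem, for a residual set of pairs no $y$ satisfies any of
the three conditions, and then (R2) holds.
\endproof


\section{Discussion}

The hypotheses of Theorem~\ref{thm:main} cannot simply be dropped. The
fields on a torus which agree to infinite order at one point with a
constant field form a closed primitive Lie algebra. It is not saturated,
and it is not on the list. Compactness matters as well: the group generated
by the holomorphic flows on $\C^2$ is $N$-transitive for every $N$, but its
closure consists of holomorphic maps. The covering is also needed, as the
fields on $S^d$ which commute with the antipodal map show.

The finite-dimensional alternative in Corollary~\ref{cor:two} is covered by
Tits's classification of $2$-transitive Lie groups, for which see
\cite{Kr}. For transitive algebras of Hamiltonian fields it is the
situation studied in \cite{GGG}, where $M$ is found to be a coadjoint orbit
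of a compact group.

\ms

Theorem~\ref{thm:main} also yields maximality statements. The following
answers, for smooth maps and in every dimension $d\geq2$, the question of
what lies above the M\"obius group. For smooth maps of $S^2$ it replaces
the $4$-transitivity of \cite{LT} by density. The corresponding fact for
polynomial vector fields was studied by Boniver and Lecomte \cite{BL}.

\begin{thm}
\label{thm:mob}
Let $G$ be a closed subgroup of $\Diff(S^d)$, $d\geq2$. If $G$ contains the
orientation preserving M\"obius transformations and one nonconformal
diffeomorphism, then it contains $\Diff_0(S^d)$.
\end{thm}

\noi\emph{Proof.} The Lie algebra $L$ of $G$ is saturated and
$G$-invariant. It contains the simple algebra $\fm=\mathfrak{so}(d+1,1)$, so
it separates points.

Suppose first that $L$ is infinite-dimensional. The isotropy of $\fm$ is
irreducible, which excludes type (K). A special conformal field has zero
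$1$-jet at some point, while the differential of its divergence is nonzero
there. This excludes types (H) and (S). Hence $L=\Vect(S^d)$, as required.

Suppose now that $L$ is finite-dimensional. We use a standard argument with
graded algebras. By \S2, $L$ embeds in the formal fields at the origin of a
stereographic chart. It contains the Euler field, so $L$ and all its ideals
are graded: $L=\bigoplus_{k\geq-1}L^k$, with $L^{-1}=\fm^{-1}$ the constant
fields. By differentiation, every nonzero ideal meets $L^{-1}$, and so
contains $\fm$. Therefore $L$ is simple.

Its Killing form pairs $L^k$ with $L^{-k}$. Hence $L^k=0$ for $k\geq2$, and
$L^1=\fm^1$ by dimension. Consequently
$\fm=L^{-1}\oplus[L^{-1},L^1]\oplus L^1$ is an ideal, and $L=\fm$. So $G$
normalizes $\fm$, and preserves the unique $\fm$-invariant conformal
structure. This contradicts the hypothesis.
\endproof

\ms

Our method needs smooth flows. It says nothing about closed groups which
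contain none, nor about the groups of homeomorphisms considered in
\cite{KT}. Being based on weak limits, it gives no bound on the number of
flows needed for a given accuracy. The classification of transitive
saturated algebras which are not primitive also remains open.


\end{document}
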